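# Constant-Factor Approximations in Almost Polynomial Time for Freeze-Tag and Degree-Bounded Minimum-Diameter Spanning Trees

Claude

*Autonomous unpublished manuscript*

**Abstract**

In the Freeze-Tag problem, a single awake robot has to wake up a swarm of $n$ robots in a metric space. A robot wakes up when it is visited, and from then on it helps with the task. The goal is to finish as early as possible. For more than twenty years, the best published approximation factor for general metrics has been $O(\sqrt{\log n})$, while only factors below $5/3$ are known to be NP-hard. We give a randomized $O(1)$-approximation with running time $n^{O((\log\log n)^{14})}$. The algorithm runs in polynomial time, with the same absolute constant as its factor, whenever the doubling dimension is at most $\log n/(\log\log n)^{15}$. (Every metric has doubling dimension at most $\log n$.) Both results extend to spanning trees of minimum diameter under degree bounds.

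Our main tool is a rounding procedure that builds a tree of height $k$ from only $\operatorname{polylog} k$ levels of a Sherali–Adams-type relaxation. It repeatedly discards most of the variables on which it has conditioned. We show how to choose these moments so that different branches of the tree rarely collide.

# 1 Introduction

Many dissemination tasks require physical contact: a device must be reached before it can be activated, charged, or handed data. If every activated device can take over part of the remaining work, the workforce may grow exponentially, and a good plan has to balance this growth against travel time. The basic model for such tasks is the *Freeze-Tag problem* of Arkin, Bender, Fekete, Mitchell, and Skutella [1].

We are given a set $V$ of $n$ robots placed at points of a metric space with distance $d$. Several robots may share a point. One robot, the *source*, is awake, and all others are asleep. Awake robots move at unit speed, and a sleeping robot wakes up when an awake one reaches it. We look for a schedule of minimum *makespan*, which is the time at which the last robot wakes up. We denote this minimum by $\mathrm{OPT}$.

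Doubling the number of awake robots in rounds gives an $O(\log n)$-approximation, and it is NP-hard to achieve a factor below $5/3$ [1]. Könemann, Levin, and Sinha [10] obtained an $O(\sqrt{\log n})$-approximation. To our knowledge, no better factor has been published for general metrics, even in quasi-polynomial time. Constant factors are known in special cases, including stars [1] and unweighted graphs with one robot per vertex [2], and there is a PTAS for $\ell_p$-spaces of fixed dimension [1]. This leaves two questions:

- Can Freeze-Tag be approximated within a constant factor in general metrics?
- Does the factor have to grow with the dimension of the space?

The result of [10] was obtained for a closely related network design problem. In the *degree-bounded minimum-diameter spanning tree problem* (BDST), we are given a metric on $n$ points and a bound $B_v\ge 3$ for each point $v$. We seek a spanning tree of minimum diameter in which each $v$ has degree at most $B_v$. For a uniform bound $B$, the factor in [10] is $O(\sqrt{\log_B n})$, and the same two questions arise.

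## 1.1 Our results

We answer the first question positively, at the price of a slightly superpolynomial running time. All our algorithms are randomized and succeed with probability at least $1/2$. Logarithms are binary, and running times omit polynomial factors in the encoding length of the distances.

**Theorem 1.1.** *Freeze-Tag admits an $O(1)$-approximation with running time $n^{O((\log\log n)^{14})}$.*

Recall that the *doubling dimension* is the smallest $\lambda$ such that every ball can be covered by $2^\lambda$ balls of half its radius. It never exceeds $\log n$. For almost this whole range, we answer the second question with a polynomial-time algorithm.

**Theorem 1.2.** *There is an absolute constant $\rho$ such that Freeze-Tag admits a polynomial-time $\rho$-approximation in all metrics of doubling dimension at most $\log n/(\log\log n)^{15}$.*

For example, this covers all normed spaces of dimension $O(\log^{0.99}n)$.

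**Theorem 1.3.** *Theorems 1.1 and 1.2 also hold for BDST, with arbitrary degree bounds $B_v\geq 3$ and without violating them.*

We do not obtain a constant factor in polynomial time for all metrics, and this remains open. Our approximation factor is very large, and we have not tried to optimize it or the exponents.

## 1.2 Further related work

Greedy strategies for Freeze-Tag were analyzed in [13]. A more recent line of work bounds the makespan in normed planes in terms of the radius of the instance (see [7] and references therein).

Growing a tree from the root by conditioning a lifted relaxation on the current root path is a standard technique. It has been used for Directed Steiner Tree [8, 11] and for max-min degree arborescences [4]. The number of levels it needs is linear in the height of the tree. For the guarantees sought there, this is known [9] or conjectured [3] to be necessary. Belgi and Nutov [5] use fewer Lasserre levels on unit-cost instances by keeping only selected layers. We exploit a different kind of slack: for Freeze-Tag, it suffices to recover a constant fraction of the *logarithm* of the number of leaves.

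We borrow the notion of an unpredictable path from Benjamini, Pemantle, and Peres [6]. We also use a pointwise form of the data-processing inequality and the double-sampling argument of Vapnik and Chervonenkis [14]. We prove the versions that we need.

## 1.3 Organization of the paper

Section 2 reduces our results to a problem on layered graphs. Section 3 develops the rounding procedure for that problem, and Sections 4 and 5 prove its correctness and bound its running time. Section 6 uses it to find large shallow trees, and Section 7 turns such trees into a schedule. Section 8 contains the remaining proofs.

# 2 High-level outline of our approach

A *binary tree* is a rooted tree on a subset of $V$ in which every vertex has at most two children. Its *depth* is the largest $d$-length of a path from the root.

A schedule that starts with one awake robot and takes time $\tau$ yields a binary tree of depth at most $\tau$ on the robots it wakes up [1]. The children of $v$ are the next robots awakened by $v$ and by the robot that awakened $v$. Moreover, if $\Delta$ is the diameter of the instance, then $\Delta/2\le\mathrm{OPT}\le\Delta\lceil\log n\rceil$. We assume that $\Delta>0$ and that $n$ exceeds a sufficiently large constant.

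## 2.1 Reducing the number of locations

Let $N$ be the number of distinct points occupied by robots, which we call *locations*. An algorithm is *fast* if it runs in time $n^{O(1)}N^{O((\log\log n)^{14})}$. All our results follow from the next statement.

**Theorem 2.1.** *Freeze-Tag admits a fast $O(1)$-approximation.*

Since $N\le n$, this gives Theorem 1.1. Theorem 1.2 follows from the lemma below. (It is proved in Section 8, along with Theorem 1.3.)

**Lemma 2.2.** *At the loss of an absolute constant factor, Freeze-Tag in doubling dimension $\lambda$ reduces in polynomial time to instances with $N\le 2^{O(\lambda\log\log n)}$.*

Our schedules consist of phases. After each phase, every robot is back at its initial location, its *home*. A robot can therefore serve in many phases without conflicts. We describe each phase by a digraph.

**Lemma 2.3.** *Let $H$ be a digraph on $V$, and give each arc $(v,w)$ the weight $\deg^+_H(v)\,d(v,w)$. There is a phase of duration $2\tau$ that wakes up all robots within weighted distance $\tau$ of the awake ones.*

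*Proof.* Take a shortest-path forest on these robots, rooted at the awake ones. Once awake, a robot $v$ visits its children in order of increasing distance, returning home after each visit. It is back from child $w$ within time $2\deg^+_H(v)\,d(v,w)$. The claim follows by induction along the forest. □

## 2.2 Finders and squads

The central task is to find a shallow tree of roughly the right size. We can afford to lose a constant factor in the exponent of the size.

**Definition 2.4.** *Let $0<c\le 1/8$, $C\ge1$, and $h\in\mathbb Z_{\ge1}$. A* $(c,C)$-finder for $h$ *takes $W\subseteq V$ and $D\ge0$. It either fails or returns a binary tree of depth at most $CD$ on $\lceil 2^{ch}\rceil$ robots of $W$. If there is a binary tree of depth at most $D$ on at least $2^h$ robots of $W$, it fails with probability at most $1/2$.*

Repetition makes this probability exponentially small, so we ignore it from now on.

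**Theorem 2.5.** *There are absolute constants $c,C$ and a fast algorithm that is a $(c,C)$-finder for every $h\le\log n$.*

Suppose that we call a finder repeatedly, removing each returned tree from $W$, until it fails. We call the returned trees *squads* and their collection an *$(h,D)$-packing*. The squads are disjoint. Every binary tree in the original set $W$ with at least $2^h$ vertices and depth at most $D$ meets one of them.

In Section 7, we compute packings for geometrically decreasing values of $h$ and connect their squads by a maximum flow. This derives Theorem 2.1 from Theorem 2.5.

## 2.3 Unpredictable paths

We build a finder for $h$ from a finder for a value $g=\operatorname{polylog}h$. The small squads become the vertices of a layered graph, and a random descent in the unknown large tree gives a random path in this graph.

Formally, a *layered graph* $G$ has layers $V_0,\dots,V_k$ and arcs from each layer to the next. Each layer is partitioned into at most $N$ *classes*, and whether an arc is present depends only on the classes of its ends. A random path $(X_0,\dots,X_k)$ in $G$ is *$g$-unpredictable* if
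$$\Pr[X_t=v\mid X_0,\dots,X_s]\le 2^{-g(t-s)}\qquad\text{for all } s<t \text{ and } v\in V_t .$$

A *$b$-branching* consists of indices $t_1<\dots<t_m$ and sets $U_i\subseteq V_{t_i}$ with $|U_1|=1$. Each vertex of $U_{i+1}$ has a parent in $U_i$ from which it is reachable, and no vertex has more than $b$ children. The *size* of the branching is $|U_m|$.

**Theorem 2.6.** *Let $k\ge10$ and $K=\lceil100\log k\rceil$. Let $g\ge K^{15}$ and $2^8\le b\le 2^{g/8}$ be integers. If $G$ has a $g$-unpredictable path, then with probability at least $1/2$ we can find a $b$-branching of size at least $b^{k/4}$, in time polynomial in $|G|$, $g$, $b^k$, and $(kN)^{K^{14}}$.*

This is our main technical result. We apply it with $k\le\log n$, so that $K=O(\log\log n)$.

# 3 Rounding with short memory

In Sections 3 to 5 we use the parameters of Theorem 2.6. We refer to the indices $0,\dots,k$ as *times*.

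## 3.1 The relaxation

Let $r=K^{14}$. Our linear program asks for a probability distribution $\mu_Q$ on $\prod_{t\in Q}V_t$ for every set $Q$ of at most $r$ times. These distributions must agree on common marginals, so we drop the subscript. Each $\mu_{\{t-1,t\}}$ must be supported on arcs. Finally, we require
$$\mu(x_A,x_t)\le 2^{-g(t-\max A)}\mu(x_A)\qquad\text{for } 0<|A|<r \text{ and } t>\max A .$$
The marginals of a $g$-unpredictable path are feasible. Fix a feasible solution $\mu$.

For values $x$ of positive probability and $t\notin A$, the *surprise* of $t$ given $A$ is
$$w(t\mid A):=\frac1g\log\frac{\mu(x_A)}{\mu(x_A,x_t)} .$$
It depends only on $x_A$ and $x_t$. The last constraint says that
$$w(t\mid A)\ge t-\max A\qquad\text{for }t>\max A. \tag{1}$$
Since prescribing more values can only lower a probability, we also have
$$w(v_m\mid A)\le\sum_{i=1}^m w(v_i\mid A\cup\{v_1,\dots,v_{i-1}\}). \tag{2}$$

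Additional conditioning rarely increases a surprise by much.

**Observation 3.1.** *Let $U,U',U''$ be finite random variables, and let $p$ denote their conditional probabilities, evaluated at the outcome. For every $\theta>0$, we have $\Pr[\,p(U\mid U',U'')<\theta\, p(U\mid U')\,]\le\theta$.*

*Proof.* The expectation of $p(U\mid U')/p(U\mid U',U'')$ is at most $\sum p(u',u'')\,p(u\mid u')=1$. Apply Markov's inequality. □

We call $x$ *regular on $Q$* if $w(t\mid A')\le w(t\mid A)+1$ whenever $A\subseteq A'\subseteq Q$ and $t\in Q\setminus A'$. By Observation 3.1 and a union bound, a sample from $\mu_Q$ fails to be regular with probability at most $6^r2^{-g}$.

## 3.2 When to forget

We want to sample a path vertex by vertex, and to obtain a branching by cloning the sampler from time to time. Two clones rarely collide if the sampled path is unpredictable given the sampler's memory.

However, $\mu$ lets us condition on fewer than $r$ earlier vertices, so the sampler has to forget. Suppose that at time $\tau$ it forgets everything except $x_\tau$ and the values on a set $\Gamma$ of earlier times. Two clones that separated after $\max\Gamma$ may now run into each other, because the constraints that kept them apart involved forgotten values.

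There are two reasons why a later time $t$ may still be safe:

- If $w(t\mid\Gamma\cup\{\tau\})$ is large, then the randomness used after $\tau$ separates the clones.
- If $w(t\mid\Gamma)\ge w(\tau\mid\Gamma)$, then the vertex at time $t$ is at least as surprising as the one at time $\tau$. By data processing, it carries no more information about the forgotten values. So the separation achieved at time $\tau$ persists.

Section 4 makes this intuition precise. Here we show that one can choose times to forget for which one of the two reasons almost always applies.

Consider an interval $[\alpha,\beta]$, a set $\Gamma$ of times with $\max\Gamma=\alpha$, and an integer $\delta\ge1$. Let $F\subseteq(\alpha,\beta)$ be a set of times, called *cuts*. For $\tau\in F$, let $\Gamma_\tau=\Gamma\cup(F\cap(\alpha,\tau))$ and $\tau^-=\max\Gamma_\tau$. A time $t<\beta$ is *exposed* if there is a cut $\tau<t-\delta$ with
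$$w(t\mid\Gamma_\tau\cup\{\tau\})<\tau-\tau^-\qquad\text{and}\qquad w(t\mid\Gamma_\tau)<w(\tau\mid\Gamma_\tau). \tag{3}$$

**Lemma 3.2.** *Let $\ell=K\delta$, and let $\Lambda$ contain at least one of any $\delta$ consecutive nonnegative integers. If $x$ is regular on $\Gamma\cup(\Lambda\cap(\alpha,\beta))$, then there is a set $F\subseteq\Lambda\cap(\alpha,\beta)$ such that*

1. *$F$ divides $[\alpha,\beta]$ into intervals of length at most $K^2\ell$,*
2. *$|F|\le3(\beta-\alpha)/\ell$, and*
3. *no time in $\Lambda$ is exposed.*

*Proof.* We choose the cuts from left to right. Let $\Gamma'$ consist of $\Gamma$ and the cuts chosen so far, and let $a=\max\Gamma'$. We stop if $\beta-a\le K^2\ell$. Otherwise, we add at most three cuts, the last of which is at least $a+\ell$. This gives property 2.

For $u,v\in\Lambda\cap(a,\beta)$, call $(u,v)$ a *step* if $v>u+\delta$ and $w(v\mid\Gamma'\cup\{u\})<2\ell$. Call $u$ *free* if no step starts at $u$. If the next cut is a free time $u\le a+2\ell$, it exposes no time in $\Lambda$, because the first inequality in (3) fails. So if there is a free time in $[a+\ell,a+2\ell]$, we cut there and are done with this round.

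Suppose that there is none. If $(a,a+\ell)$ contains a free time, let $u$ be the last one and cut at $u$. Otherwise, let $u=a$. Next, cut at the first time $v_0\in\Lambda$ after $u$. Since $v_0-u\le\delta$, this cut exposes nothing, by (1). Let $\Gamma''=\Gamma'\cup\{u,v_0\}$.

We have $v_0<a+2\ell$, and no time in $\Lambda\cap[v_0,a+2\ell]$ is free. We can therefore follow steps $v_0,v_1,\dots,v_m$ until $v_m>a+2\ell$ for the first time. Each step is longer than $\delta$, so $m\le2K$. By (2) and regularity,
$$w(v_m\mid\Gamma'')\le\sum_{i=1}^m\bigl(w(v_i\mid\Gamma'\cup\{v_{i-1}\})+1\bigr)\le 6K\ell .$$

Finally, cut at a time $\tau\in\Lambda\cap(a+2\ell,\beta)$ that minimizes $w(\tau\mid\Gamma'')$. The second inequality in (3) then fails for all later times in $\Lambda$. By (1), we have $\tau-v_0\le w(\tau\mid\Gamma'')\le6K\ell\le K^2\ell$, which gives property 1. □

Properties 1 and 2 can be met even if $x$ is not regular, by always cutting at the first time of $\Lambda$ after $a+\ell$.

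## 3.3 Blocks

We apply Lemma 3.2 recursively. Let $L_j=K^{3j}$, and let $J\ge1$ be minimal with $L_J\ge k$. Then $J\le\log k\le K/100$. For $2\le j\le J$, set
$$\delta_j=L_{j-2},\qquad \ell_j=K\delta_j,\qquad \gamma_j=\max\{1,\delta_j/K^7\}.$$
Divide the nonnegative integers into *cells* of $\gamma_j$ consecutive numbers. The *grid* $\Lambda_j$ contains one uniformly random number from each cell, and all these choices are independent. As $2\gamma_j-1\le\delta_j$, the grid satisfies the assumption of Lemma 3.2.

Given the grids and values $x$, we define nested intervals called *blocks*. The only block of level $J$ is $[0,k]$.

For a block $[\alpha,\beta]$ of level $j\ge2$, let $\Gamma$ consist of $0$ and all cuts of its ancestors that are at most $\alpha$. The cut set of the block is the lexicographically first set with properties 1–3, for $\Lambda=\Lambda_j$ and $\delta=\delta_j$. If there is none, it is the first set with properties 1 and 2. The resulting intervals are the children of the block, and they have level $j-1$.

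A block of level 1 is cut at all its interior times. Thus a block of level $j$ has length at most $L_j$ and at most $3K^5$ cuts.

The relaxation gives no joint distribution for all of $x$, but the construction is local. Let $Q_t$ consist of time $0$, all times within distance $L_1$ of $t$, and, for each $j\ge2$, the times of $\Lambda_j$ within distance $L_j$ of $t$. The blocks containing $[t-1,t]$ and their cut sets depend only on the values on $Q_t$. Since $L_j/\gamma_j\le K^{13}$, we have
$$|Q_t|\le3JK^{13}\le r/30 .$$

## 3.4 The sampler and the algorithm

Fix the grids. We describe the memory of the sampler at time $t$, before and after forgetting.

- For $1\le t\le k$, the state $Z_t$ lists the blocks containing $[t-1,t]$ and their cut sets. It also lists the values at $0$, at $t$, and at all cuts of these blocks before $t$.
- A time $0<t<k$ is a cut of exactly one block. The state $Y_t$ lists this block, its ancestors, and their cut sets. It also lists the values at $0$ and at all cuts of these blocks up to $t$.

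By locality, $\mu$ defines a distribution for each $Z_t$. The state $Y_t$ can be read off from $Z_t$ and also from $Z_{t+1}$. Both ways give it the same distribution, because $|Q_t\cup Q_{t+1}|\le r$.

The *sampler* is the Markov chain $Z_1,Y_1,Z_2,Y_2,\dots,Z_k$. It draws $Z_1$ from its distribution under $\mu$, reads off $Y_t$ from $Z_t$, and draws $Z_{t+1}$ from its conditional distribution under $\mu$ given $Y_t$. By induction, every $Z_t$ has the same distribution in the sampler as under $\mu$.

From now on, $X_t$ denotes the value at time $t$ in $Z_t$. Since $Z_t$ contains the values at both $t-1$ and $t$, the sequence $X_1,\dots,X_k$ is a path in $G$.

---

**Algorithm 1:** BRANCH$(S)$, for $S=\{t_1<\dots<t_m\}\subseteq\{1,\dots,k-1\}$

1. Draw the grids.
2. Run one copy of the sampler up to $Y_{t_1}$. It forms generation 1.
3. For $i=1,\dots,m-1$, continue each copy of generation $i$ independently $b$ times up to $Y_{t_{i+1}}$. These continuations form generation $i+1$.
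4. Call a copy of generation $i$ *alone* if no other copy of this generation has the same vertex $X_{t_i}$.
5. For each $i$, return the set $U_i$ of vertices $X_{t_i}$ of those copies that are alone and all of whose ancestors are alone.

---

The output is always a $b$-branching.

**Theorem 3.3.** *There is a set $S$ for which Algorithm 1 returns a branching of size at least $b^{k/4}$ with probability at least $2^{-k-2}$.*

**Theorem 3.4.** *We can compute a feasible $\mu$ and run Algorithm 1 in time polynomial in $|G|$, $g$, $b^k$, and $(kN)^r$.*

Theorem 2.6 follows by running Algorithm 1 $2^{k+2}$ times for every $S$ and keeping the largest output.

# 4 Proof of correctness (Theorem 3.3)

Consider one run of the sampler. A time $0<t<k$ is *bad* if, for some $j\ge2$,

- it is exposed in a block of level $j$, or
- it lies in $(\tau-2\delta_j,\tau+\delta_j]$ for a cut $\tau$ of a block of level $j$.

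Otherwise, $t$ is *good*. We show that most times are good, and that the sampler is unpredictable between good times.

**Lemma 4.1.** *Over the grids and the run, the expected number of bad times is at most $0.13k$.*

*Proof.* Fix a level $j\ge2$. Its blocks have at most $3k/\ell_j$ cuts in total. So at most $9k/K$ times are bad because they are close to one of these cuts.

Whether $t$ is exposed in its block of level $j$ is determined by $Z_t$. We may therefore compute the probability of this event under $\mu$.

Fix an interval $[\alpha,\beta]$ of length at most $L_j$, and let $\Lambda'$ be an independent copy of $\Lambda_j$. Let $Q$ consist of $0$, the times of $\Lambda_j\cup\Lambda'$ in $(\alpha,\beta)$, and, for each $i>j$, the times of $\Lambda_i$ within distance $L_i$ of $\alpha$. Then $|Q|\le r$. Draw $x$ from $\mu_Q$.

Let $\nu$ be the number of times of $\Lambda'$ exposed in $[\alpha,\beta]$ if this interval is a block of level $j$, and let $\nu=0$ otherwise. Each time lies in $\Lambda'$ with probability $1/\gamma_j$, and the blocks do not depend on $\Lambda'$. Hence the interval contributes $\gamma_j\mathbb E[\nu]$ to the expected number of exposed times.

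Condition on the grids of higher levels, on the unordered pair of points that $\Lambda_j$ and $\Lambda'$ have in each cell, and on $x$. This determines whether $[\alpha,\beta]$ is a block of level $j$, and it determines $\Gamma$. The set $Q$ is symmetric in the two grids. So independent fair coins still decide which point of each pair belongs to $\Lambda_j$.

Assume that the interval is a block and that $x$ is regular on $Q$. By Lemma 3.2, the chosen cut set exposes no time of $\Lambda_j$. If $\gamma_j=1$, this means that $\nu=0$.

In general, there are at most $(k+1)^{3K^5}\le2^{K^6}$ candidate cut sets in $Q$, and each exposes a fixed subset of $Q$. If this subset contains a point of the pair in more than $K^7$ cells, then it avoids $\Lambda_j$ with probability at most $2^{-K^7}$. So $\nu>K^7$ has probability at most $2^{K^6-K^7}$.

Altogether, $\gamma_j\nu\le\delta_j$ except with probability $\varepsilon=2^{K^6-K^7}+6^r2^{-g}$. We always have $\gamma_j\nu\le k^2$, and $\nu=0$ unless the interval is a block with at least one cut. Summing over at most $k^2$ intervals, the expected number of exposed times on level $j$ is at most
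$$\delta_j\cdot 3k/\ell_j+k^4\varepsilon\le4k/K .$$
All levels together thus contribute at most $13kJ/K\le0.13k$. □

Now fix the grids. For random variables $U,U'$ of the run, let $\iota(U\mid U')=-\frac1g\log p(U\mid U')$. Here $p$ is the conditional probability *in the sampler*, evaluated at the outcome. We have to relate $\iota$ to $w$.

Let $B=[\alpha,\beta]$ be a block, and let $a$ be $\alpha$ or a cut of $B$. The *record* of $B$ at $a$ consists of

- a *shape*, which lists $a$, the block $B$, its ancestors, and their cut sets, and
- the values on its *domain* $A$, which consists of $0$ and all cuts of these blocks up to $a$.

Note that $\max A=a$. The record is part of $Y_t$ for all $a<t<\beta$. It is therefore passed on unchanged, and whether a run has a given record can be read off from any one $Z_t$ with $a<t\le\beta$.

If $\tau$ is a cut of $B$, then $Y_\tau$ is the record of $B$ at $\tau$. We write $\Xi_\tau$ for the record of $B$ at the preceding cut $\tau^-$, or at $\alpha$ if $\tau$ is the first cut. Thus $Y_\tau$ carries the same information as $(\Xi_\tau,X_\tau)$.

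**Lemma 4.2.** *Let $\eta=1/100$. With probability at least $0.99$, the run has the following properties.*

1. *For each of its records $\xi$, with $a,\beta,A$ as above, and each $a<t\le\beta$, we have $|\iota(X_t\mid\xi)-w(t\mid A)|\le\eta$. Here we condition on the event that the run has record $\xi$.*
2. *For $0<s\le a<t$, we have $\iota(X_t\mid Y_s)\ge\iota(X_t\mid Y_a)-\eta$.*
3. *For $0<s<\tau<t$, we have*
$$\iota(X_t\mid Y_s,\Xi_\tau)-\iota(X_t\mid\Xi_\tau)\ \ge\ \iota(X_\tau\mid Y_s,\Xi_\tau)-\iota(X_\tau\mid\Xi_\tau)-\eta .$$

*Proof.* For property 1, recall that $Z_t$ is distributed as under $\mu$. Hence
$$\Pr[\xi]=\theta\,\mu(x_A)\qquad\text{and}\qquad\Pr[\xi,\,X_t=x_t]=\theta'\mu(x_A,x_t)$$
for some $\theta,\theta'\le1$. Fix the shape and $t$, which also fixes $A$. Summing over the values shows that the outcomes with $\theta<2^{-\eta g}$ have total probability at most $2^{-\eta g}$. The same holds for $\theta'$. For all other outcomes, $|\log(\theta'/\theta)|\le\eta g$, as required. There are at most $(k+2)^{K^6}\le 2^{K^7}$ shapes.

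Each instance of property 2 fails with probability at most $2^{-\eta g}$. This follows from Observation 3.1, because $\iota(X_t\mid Y_s,Y_a)=\iota(X_t\mid Y_a)$ by the Markov property.

For property 3, Bayes' rule rewrites the two differences as
$$\iota(Y_s\mid X_t,\Xi_\tau)-\iota(Y_s\mid\Xi_\tau)\qquad\text{and}\qquad\iota(Y_s\mid X_\tau,\Xi_\tau)-\iota(Y_s\mid\Xi_\tau).$$
By the Markov property, $\iota(Y_s\mid X_\tau,\Xi_\tau)=\iota(Y_s\mid X_t,X_\tau,\Xi_\tau)$. By Observation 3.1, this exceeds $\iota(Y_s\mid X_t,\Xi_\tau)+\eta$ with probability at most $2^{-\eta g}$.

The total failure probability is at most $(2k\,2^{K^7}+2k^3)\,2^{-\eta g}\le0.01$. □

**Lemma 4.3.** *In a run with the properties of Lemma 4.2, any two good times $s<t$ satisfy $\iota(X_t\mid Y_s)\ge(t-s)/4$.*

*Proof.* Suppose that $a\ge s$ is a cut of a block $[\alpha,\beta]$, and let $A$ be the domain of $Y_a$. Properties 1 and 2 and inequality (1) give
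$$\iota(X_u\mid Y_s)\ \ge\ w(u\mid A)-2\eta\ \ge\ u-a-2\eta\qquad\text{for } a<u\le\beta. \tag{4}$$

Let $B$ be the block of lowest level that contains $[s-1,t]$, and let $j$ be its level. Let $\tau$ be its first cut with $\tau\ge s$. By the choice of $B$, this cut exists and $\tau<t$. From (4) we get
$$\iota(X_t\mid Y_s)\ge t-\tau-2\eta. \tag{5}$$
If $j=1$, then $\tau=s$ and we are done.

Let $j\ge2$. As $s$ and $t$ are good, we have $\tau^-<s\le\tau-2\delta_j$ and $t>\tau+\delta_j$, and $t$ is not the right end of $B$. We claim that
$$\iota(X_t\mid Y_s)\ge(\tau-s)/2-5\eta. \tag{6}$$
Since $t$ is not exposed, one of the inequalities in (3) fails. If the first one fails, then $w(t\mid\Gamma_\tau\cup\{\tau\})\ge\tau-s$, and (4) with $a=\tau$ gives (6).

Otherwise, $w(t\mid\Gamma_\tau)\ge w(\tau\mid\Gamma_\tau)$. The child $[\tau^-,\tau]$ of $B$ is cut into intervals of length at most $L_{j-2}=\delta_j$, so it has a cut $a\in[s,s+\delta_j)$. Applying (4) to this cut yields
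$$\iota(X_\tau\mid Y_s)\ge\tau-s-\delta_j-2\eta\ge(\tau-s)/2-2\eta .$$
Because $\tau^-<s<\tau$, the value of $Y_s$ in this run determines $\Xi_\tau$. The domain of $\Xi_\tau$ is $\Gamma_\tau$. Properties 3 and 1 now give
$$\iota(X_t\mid Y_s)\ \ge\ \iota(X_\tau\mid Y_s)+w(t\mid\Gamma_\tau)-w(\tau\mid\Gamma_\tau)-3\eta ,$$
which proves (6).

Together, (5) and (6) imply $\iota(X_t\mid Y_s)\ge(t-s)/3-5\eta\ge(t-s)/4$. □

*Proof of Theorem 3.3.* By Lemma 4.1 and Markov's inequality, more than $0.4k$ times are bad with probability at most $1/3$. So with probability at least $1/2$, the run has at least $k-1-0.4k\ge k/2$ good times and has the properties of Lemma 4.2.

There are $2^{k-1}$ possible sets of good times. By Lemma 4.3, there is thus a fixed set $S=\{t_1<\dots<t_m\}$ with $m\ge k/2$ such that, with probability at least $2^{-k}$,
$$p(X_t\mid Y_s)\le2^{-g(t-s)/4}\qquad\text{for all } s<t\text{ in }S. \tag{7}$$

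Run Algorithm 1 with this $S$, and fix one of the $b^{m-1}$ copies of the last generation. Its history is distributed as a run of the sampler. Condition on the grids and on this history, and assume that it satisfies (7).

Let $i'<i$. At most $b^{i-i'}$ copies of generation $i$ have their last ancestor on the fixed history in generation $i'$. Each of them continues independently of that history from $Y_{t_{i'}}$. It therefore hits the vertex of the fixed history at time $t_i$ with probability at most $2^{-g(i-i')/4}$.

As $b\le2^{g/8}$, the probability of any such collision is at most $k^22^{-g/8}\le1/2$. Hence $\mathbb E|U_m|\ge2^{-k-1}b^{m-1}$. Since $|U_m|\le b^{m-1}$ always holds, we have with probability at least $2^{-k-2}$ that
$$|U_m|\ge2^{-k-2}b^{m-1}\ge b^{-0.15k}\,b^{0.4k}=b^{k/4},$$
where we used $k\ge10$ and $b\ge2^8$. □

# 5 Proof of runtime (Theorem 3.4)

Take a $g$-unpredictable path, and replace each vertex by an independent uniformly random vertex of its class. The result is again a path, and by averaging it is again $g$-unpredictable. So the linear program has a solution in which $\mu(x_Q)$ depends only on the classes of the values.

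The program restricted to such solutions has $(kN)^{O(r)}$ variables and constraints. Its coefficients have bit length polynomial in $|G|$, $g$, and $r$. We solve this restricted program.

For such a solution, surprises depend only on classes, and hence so do blocks and cuts. To find a cut set, we test at most $2^{K^6}\le k^r$ candidates. Each test of (3) is a comparison of rational numbers.

We compute a transition of the sampler by enumerating all sequences of classes on $Q_{t+1}$. The transition first draws the new blocks, their cuts, and the class of $X_{t+1}$. It then draws a uniformly random vertex of this class. Algorithm 1 performs at most $kb^k$ transitions. □

# 6 Constructing finders (Theorem 2.5)

## 6.1 Decomposing a tree

A *profile* for $k$ and $D$ is a sequence $d_0,\dots,d_{k-1}$ with $d_i=n_iD/k$, where the $n_i$ are positive integers of sum at most $2k$. There are at most $\binom{2k}{k}\le4^k$ profiles, and each satisfies $\sum_i d_i\le2D$.

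**Lemma 6.1.** *Let $T$ be a binary tree of depth at most $D$, and let $|T|\ge s_0\ge\dots\ge s_k\ge1$ be integers. There are partitions $\mathcal P_0,\dots,\mathcal P_k$ of $T$ into subtrees, called* pieces, *a profile, and a set $\Omega$ of at least $|T|/4^k$ vertices such that*

- *each partition refines the previous one,*
- *every $P\in\mathcal P_i$ satisfies $s_i\le|P|\le3s_i-2$, and*
- *for $v\in\Omega$ and $i<k$, the roots of the pieces of $\mathcal P_i$ and $\mathcal P_{i+1}$ containing $v$ are at distance at most $d_i$ in $T$.*

*Proof.* To partition a tree with at least $s$ vertices, repeatedly cut off a minimal full subtree with at least $s$ vertices. Such a subtree has at most $2s-1$ vertices. When fewer than $s$ vertices remain, attach them to the last subtree that was cut off. Applying this recursively gives the partitions.

For each vertex, the $k$ distances in question sum to at most $D$. Rounding them up to positive multiples of $D/k$ gives a profile. Let $\Omega$ be the set of vertices with the most common profile. □

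The *children* of $P\in\mathcal P_i$ are the pieces of $\mathcal P_{i+1}$ contained in $P$.

**Observation 6.2.** *Consider an $(h,d_i)$-packing, computed by a $(c,C)$-finder on a set containing $T$. If at least $2^h$ children of $P\in\mathcal P_i$ meet $\Omega$, then some squad $R(P)$ meets $P$ and has its root within distance $(C+1)d_i$ of the root of $P$. Each squad $R$ equals $R(P)$ for at most $|R|$ pieces $P\in\mathcal P_i$.*

*Proof.* The paths from the root of $P$ to the roots of these children form a binary tree in $P$ with at least $2^h$ vertices and depth at most $d_i$. Let $R(P)$ be a squad that meets this tree. The last claim holds because the pieces of $\mathcal P_i$ are disjoint. □

## 6.2 From small finders to large ones

Let $g(h)=\lceil100\log h\rceil^{15}$.

**Lemma 6.3.** *For every $c$ there is a constant $h_0$ such that the following holds for $h_0\le h\le\log n$. A fast $(c,C)$-finder for $g(h)$ yields a fast $(c/256,\,84C)$-finder for $h$.*

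*Proof.* Let $g=g(h)$, $k=\lfloor h/(4g)\rfloor$, and $b=\lfloor2^{cg}\rfloor$. Choose $h_0$ so that $k\ge50$ and $b\ge2^8$.

*The algorithm.* We try every profile and every sequence $0\le i_0<\dots<i_{\kappa}<k$ with $\kappa+1\ge k/2$. Layer $t$ of a layered graph consists of the squads of a $(g,d_{i_t})$-packing of $W$, and each layer has its own packing. We join a squad of layer $t$ to a squad of layer $t+1$ if their roots are within distance
$$e_t=(C+1)(d_{i_t}+d_{i_{t+1}})+\sum_{i_t\le i<i_{t+1}}d_i .$$
Squads of a layer whose roots share a location form a class.

We run the algorithm of Theorem 2.6 on this graph. As $b^k\le n$ and $\kappa\le\log n$, the whole procedure is fast. Note that $b^{\kappa/4}\ge2^{ch/256}$, because $b\ge2^{cg/2}$ and $\kappa\ge h/(32g)$.

Suppose that we obtain a branching $U_1,\dots,U_m$ of size at least $b^{\kappa/4}$. Start with only the root of the squad in $U_1$ awake. In phase $q$, apply Lemma 2.3 to the following digraph. It contains the arcs of the squads in $U_q$. For each child of such a squad, it also contains an arc from a separate robot of the squad to the root of the child.

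Squads of one layer are disjoint, so all out-degrees are at most 3. Hence the roots of $U_{q+1}$ wake up within time $6\bigl(2Cd_{i_{t_q}}+\sum_{t_q\le t<t_{q+1}}e_t\bigr)$. Since $\sum_te_t\le(2C+3)\cdot 2D$, all phases together take time at most $84CD$. We convert this schedule into a binary tree and delete leaves until it has the required size.

*Existence of an unpredictable path.* Assume that $W$ carries a binary tree of depth at most $D$ with at least $2^h$ vertices. Delete leaves until $2^{4gk}$ vertices remain, and apply Lemma 6.1 with $s_i=2^{4g(k-i)}$.

For $i=k-1,\dots,0$ in this order, call a piece of $\mathcal P_i$ *wide* if at least $2^{2g}$ of its children meet the current set $\Omega$. If the wide pieces contain at least half of $\Omega$, restrict $\Omega$ to them and call the index $i$ wide. Otherwise, restrict $\Omega$ to the other pieces. Later rounds remove only whole pieces of $\mathcal P_i$, so they do not change the status of the remaining ones.

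Let $i_0<\dots<i_\kappa$ be the wide indices. Every piece has at most $3\cdot2^{4g}$ children, so
$$2^{4gk}/8^k\le|\Omega|\le(3\cdot2^{4g})^{\kappa+1}(2^{2g})^{k-\kappa-1}.$$
As $2^g\ge24$, this gives $\kappa+1\ge k/2$.

Now descend from the unique piece of $\mathcal P_0$, always moving to a uniformly random child that meets $\Omega$. Let $X_t=R(P)$, where $P$ is the piece visited in $\mathcal P_{i_t}$. By Observation 6.2, this is a path in the graph built for this profile and these indices.

Given the descent down to $\mathcal P_{i_s}$, each piece of $\mathcal P_{i_t}$ is visited with probability at most $2^{-2g(t-s)}$. Each squad represents at most $2^g$ pieces. So the path is $g$-unpredictable, and Theorem 2.6 applies. □

*Proof of Theorem 2.5.* Enumerating all tree shapes on $2^h$ vertices, together with a location for each vertex, gives a $(1/8,1)$-finder with running time $n^{O(1)}(2^hN)^{O(2^h)}$. It is fast if $2^h=O(\log\log n)$.

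For $h\le\log n$, we apply Lemma 6.3 up to three times, and switch to enumeration earlier if the parameter drops below the largest of the three constants $h_0$. After three applications, the parameter is $g(g(g(h)))\le(\log\log\log\log n)^{O(1)}$, so enumeration is fast. □

# 7 Waking up all robots (Theorem 2.1)

Throughout this section, $D\ge\mathrm{OPT}$ is given. Thus all distances are at most $2D$, and there is a binary tree $T$ on $V$ of depth at most $D$. The constants $c,C$ are those of Theorem 2.5.

**Lemma 7.1.** *Let $2\le q\le n$, and assume that at least $n/q$ robots are awake. A fast algorithm finds phases of total duration $O(D)$ after which at least $n/(6\log^3q)^{17}$ robots are awake.*

*Proof.* Let $M$ be the power of two with $M\le\log q<2M$, and let $s_i=2^{M/2^i}$. Let $k$ be the number of indices $i\ge0$ with $s_i\ge(6M^3)^4$. If $k=0$, then $q<s_0^2<(6M^3)^8$, and there is nothing to do. Otherwise, $2^k\le M/8$ and $s_{k-1}<(6M^3)^8$.

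Apply Lemma 6.1 to $T$ and $s_0,\dots,s_k$. We obtain a profile and a set $\Omega$ with $|\Omega|\ge n/M^2$. While some piece $P\in\mathcal P_i$ with $i<k$ satisfies $0<|P\cap\Omega|<|P|/(2M^3)$, remove $P$ from $\Omega$. This removes at most $kn/(2M^3)$ vertices, so $|\Omega|\ge n/(2M^2)$ at the end.

Afterwards, every piece of $\mathcal P_i$ that meets $\Omega$, for $i<k$, has at least
$$\frac{s_i}{2M^3\cdot3s_{i+1}}=\frac{\sqrt{s_i}}{6M^3}\ge s_i^{1/4}$$
children that meet $\Omega$.

*The flow.* For $0\le i<k$, let layer $i$ consist of the squads of an $(M/2^{i+2},d_i)$-packing of $V$. Each has $m_i=\lceil s_i^{c/4}\rceil\le s_i$ robots. Join squads of layers $i$ and $i+1$ if their roots are within distance $e_i=(C+1)(d_i+d_{i+1})+d_i$.

Give capacity 1 to the squads of the last layer, and capacity $3s_i^2$ to those of any other layer $i$. Compute a maximum integral flow from the first layer to the last. The algorithm does this for all profiles and keeps the largest flow.

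For the profile above, Observation 6.2 assigns a path of squads to every $v\in\Omega$. A squad of layer $i$ lies on at most $3s_i^2$ of these paths. Keeping one path for each endpoint gives a feasible flow of value at least $|\Omega|/(3s_{k-1}^2)\ge n/(6M^3)^{17}$. It therefore suffices to wake up all squads that carry flow.

*The phases.* We assign a *caller* to each such squad. In a layer $i\ge1$, the caller is the root of some squad that sends flow to it. Each caller then has at most $3s_{i-1}^2\le s_i^5$ squads. The squads of layer 0 are distributed evenly among the awake robots, each of which gets at most $\lceil q\rceil\le s_0^5$ of them. Set $e_{-1}=2D$.

In phase $i$, arrange the squads of each caller in a balanced $m_i$-ary tree. Its height is at most $20/c$. We apply Lemma 2.3 to the digraph consisting of

- an arc from each caller to the root of its top squad,
- the arcs inside the squads, and
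- for each child of a squad, an arc from a separate robot of the squad to the root of the child.

All out-degrees are at most 4. Roots of squads with the same caller are within distance $2e_{i-1}$ of each other. So phase $i$ takes time $O(e_{i-1}+d_i)$, and these times sum to $O(D)$. □

**Lemma 7.2.** *Let $1\le s\le n$ be an integer, and assume that at least $n/s$ robots are awake. In time $n^{O(1)}(sN)^{O(s)}$ we can find, with probability at least $1/3$, phases of total duration $O(D)$ that wake up all robots.*

*Proof.* Let $m=\lceil n/s\rceil$. Introduce a variable $y_P\ge0$ for every binary tree $P$ with at most $3s$ vertices and depth at most $D$, and require
$$\sum_Py_P\le m\qquad\text{and}\qquad\sum_{P\ni v}y_P=1\quad\text{for all }v\in V .$$
The partition of $T$ in the proof of Lemma 6.1 shows that this system is feasible. By averaging over permutations of co-located robots, we may assume that $y_P$ depends only on the shape of $P$ and the locations of its vertices. This leaves $(sN)^{O(s)}$ variables.

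Draw $P_1,\dots,P_m$ independently. Each equals $P$ with probability $y_P/m$ and is empty with the remaining probability. Let $H$ be the union of these trees, with arcs directed away from their roots.

A robot $v$ lies in one of the trees with probability at least $1-1/e$. Condition on the first index $i$ with $v\in P_i$ and on $P_i$. Any other tree then contains a given robot with probability at most $1/(m-1)$. So every vertex of $P_i$ has expected out-degree at most 4 in $H$.

By Markov's inequality, the path to $v$ in $P_i$ has weight at most $20D$ with probability at least $0.8$. The expected number of robots within weighted distance $20D$ of a root is thus at least $n/2$. With probability at least $1/3$, their number is at least $n/4$.

We wake up the at most $m$ roots directly, apply Lemma 2.3 to $H$, and finish with two doubling rounds. □

*Proof of Theorem 2.1.* Apply Lemma 7.1 three times, starting with $q=n$. Afterwards, at least $n/s$ robots are awake, for some $s=O((\log\log\log n)^{51})=O(\log\log n)$. Then apply Lemma 7.2, repeating it to boost its success probability. The procedure is fast, and the schedule has makespan $O(D)$.

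We run it for the $O(\log\log n)$ values $D=2^i\Delta$ between $\Delta/2$ and $2\Delta\lceil\log n\rceil$, and return the best complete schedule. One of these values lies in $[\mathrm{OPT},2\,\mathrm{OPT}]$. □

# 8 Additional proofs

*Proof of Lemma 2.2.* Let $\varepsilon=\Delta/(\log n+1)^2$, and choose a maximal set of locations with pairwise distances greater than $\varepsilon$. It has $2^{O(\lambda\log\log n)}$ elements. Move every robot to the nearest one. This changes each distance by at most $2\varepsilon$.

As $\Delta\le2\,\mathrm{OPT}$, it suffices to convert a schedule of makespan $\tau$ for either instance into one of makespan $6\tau+12\Delta$ for the other. We rebalance along heavy paths, in the spirit of the pseudo-balanced trees of [1].

Take the binary tree of the schedule. Decompose it into paths by always continuing to a child with the most descendants. Every path from the root meets at most $\log n+1$ of these paths. Replace each of them, say $(v_1,\dots,v_m)$, as follows: join $v_1$ to the first vertex of each half of $(v_2,\dots,v_m)$, and recurse on the two halves.

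All out-degrees are now at most 3. Every robot is reached through a subsequence of its old root path, using at most $(\log n+1)^2$ arcs. In the other instance, this path has length at most $\tau+2\Delta$. Lemma 2.3 completes the proof. □

*Proof of Theorem 1.3.* We may assume that $B_v\le n$. Guess a leaf $z$ of an optimal tree. Place $B_v-2$ robots at every point $v$, and let one robot at $z$ be the source. This instance has at most $n^2$ robots and the same doubling dimension.

Root the optimal tree at $z$. A robot arriving at $v$ can, together with the robots located there, continue to all of the at most $B_v-1$ children of $v$ at once. So the optimal makespan is at most the optimal diameter.

Conversely, consider any schedule, and fix a first visitor for each point $v\ne z$. Let the parent of $v$ be the last earlier point of which this robot was the first visitor, or the robot's home if there is no such point. By the triangle inequality, this defines a spanning tree whose depth is at most the makespan.

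A point $v$ gets at most one child from its first visitor and at most one from each of its own $B_v-2$ robots. Its degree is therefore at most $B_v$, and the diameter of the tree is at most twice the makespan. □
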